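\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Absolutely minimal solutions of the Whitney extension problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Whitney's extension problem in $C^{m-1,1}(\R^n)$, $n\geq 2$, has an absolutely minimal solution whenever it has a solution. This is an extension of least seminorm which is again optimal, for its own boundary jets, on every open set disjoint from the data. The result holds in every order and for vector-valued functions. It settles the existence of absolutely minimal Lipschitz extensions of maps between Euclidean spaces, and Le Gruyer's corresponding problem in $C^{1,1}$. For vector-valued maps we also obtain minimizers of the supremum of the Hilbert--Schmidt norm of $\nabla^m F$ that are optimal on every regular open set. The proofs use convex integration and Baire category in place of a comparison principle.
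\end{abstract}

\section{Introduction}

Given a set $E\subset\R^n$ and a function $f$ on $E$, Whitney's extension problem \cite{W1} asks whether $f$ is the restriction of a function of prescribed smoothness on $\R^n$, and how small the norm of such a function can be. For the class $C^{m-1,1}$ the answer, up to a constant factor, is the finiteness principle. It was proved by P.~Shvartsman for $m=2$, conjectured in general by Y.~Brudnyi and Shvartsman, and established by C.~Fefferman \cite{F1}. See Carruth, Frei-Pearson, Israel and Klartag \cite{CFIK} for a coordinate-free proof and further history. The factor in the principle cannot in general be brought close to $1$ \cite{FK}, and Fefferman developed separate methods to construct extensions of nearly least norm \cite{F2,F3}. For $m\leq 2$ there are explicit extensions of least seminorm \cite{Wells,ALM}.

We work in the space $\cX=C^{m-1,1}(\R^n,\R^q)$ with the seminorm used in \cite{CFIK},
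\begin{equation}\label{norm}
\|F\|:=\sup_{x\neq y}\frac{1}{|x-y|}\Bigl(\sum_{|\alpha|=m-1}|\partial^\alpha F(x)-\partial^\alpha F(y)|^2\Bigr)^{1/2}.
\end{equation}
Write $J_xF$ for the Taylor polynomial of degree $m-1$ of $F$ at $x$. For $S\subset\R^n$ put
\[
L(F;S):=\inf\{\|H\|: H\in\cX,\ J_xH=J_xF \text{ for all } x\in S\}.
\]
For $m=1$ this is the Lipschitz constant of $F|_S$, by Kirszbraun's theorem. For $m=2$, $q=1$ it is Le Gruyer's Lipschitz constant of a $1$-field \cite{LG}.

An extension of least seminorm may be far from optimal away from the place where the supremum is attained. Following G.~Aronsson \cite{A}, we call $F$ \emph{absolutely minimal off $E$} if
\[
L(F;\overline U)=L(F;\partial U)\qquad\text{for every nonempty open set } U\subset\R^n\setminus E.
\]
For $m=q=1$ such an extension always exists \cite{A}, and on bounded domains it is unique \cite{J}. That theory rests on comparison principles, which are lost when $m$ or $q$ exceeds $1$. Naor and Sheffield \cite{NS} proved existence for tree-valued maps. Sheffield and Smart \cite{SS} treated $\R^q$-valued maps on finite graphs, and showed that uniqueness fails on $\R^2$. Le Gruyer \cite{LG} raised the problem for $m=2$. Le Gruyer and Phan \cite{LP} proved that Wells's extension solves it for finite $E$, but not for all $E$. For general data, Hirn and Le Gruyer \cite{HL} constructed extensions that are absolutely minimal up to small errors. To our knowledge, existence for general data has remained open for every $(m,q)\neq(1,1)$ and $n\geq 2$. We prove it in all these cases.

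\begin{theorem}\label{thm1}
Let $n\geq 2$ and $(m,q)\neq(1,1)$. Let $E\subset\R^n$ be nonempty and closed, and suppose that $f:E\to\R^q$ has an extension in $\cX$. Then $f$ has an extension of least seminorm that is absolutely minimal off $E$. The same is true if $(m-1)$-jets, instead of values, are prescribed on $E$.
\end{theorem}

We deduce this from a theorem on the Dirichlet problem. Let $\cS$ be the space of symmetric $m$-linear maps from $(\R^n)^m$ to $\R^q$, so that $\nabla^mF(x)\in\cS$ almost everywhere. Fix a norm $|\cdot|$ on $\cS$. For open $U\subset\R^n$ set
\[
\|F\|_U:=\esssup_{x\in U}|\nabla^mF(x)|.
\]
The seminorm \eqref{norm} equals $\|F\|_{\R^n}$ for a certain norm on $\cS$, which we call the \emph{Lipschitz norm}; see \eqref{lipnorm}. Write $H\sim_UF$ if $J_xH=J_xF$ for all $x\notin U$. We say that $F$ is \emph{minimal on $U$} if $\|F\|_U\leq\|H\|_U$ for every $H\in\cX$ with $H\sim_UF$. An open set $U\subset\Omega$ is \emph{regular in $\Omega$} if $U=\Omega\cap\inte\overline U$.

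\begin{theorem}\label{thm2}
Let $n\geq 2$, and suppose that the norm on $\cS$ is admissible in the sense of Definition \ref{adm}. Let $\Omega\subsetneq\R^n$ be open and let $F_0\in\cX$. Then there exists $F\in\cX$ with $F\sim_\Omega F_0$ that is minimal on every open set regular in $\Omega$.

For the Lipschitz norm with $m=1$, $q\geq2$, or with $m=2$, $q=1$, we can take $F$ to be minimal on every open subset of $\Omega$.
\end{theorem}

The following norms are admissible:
\begin{itemize}
\item the Lipschitz norm, for $(m,q)\neq(1,1)$;
\item the norm $\max_{|\alpha|=m}|\partial^\alpha F|$, for $m\geq2$;
\item the Hilbert--Schmidt norm, for $q\geq2$ and every $m$;
\item every unitarily invariant matrix norm, for $q\geq 2$ and $m=1$.
\end{itemize}
The first conclusion of Theorem \ref{thm2} implies minimality on every open $U\subset\Omega$ with $\Vol(\Omega\cap\partial U)=0$, since such a set differs from $\Omega\cap\inte\overline U$ by a null set. The Hilbert--Schmidt norm with $m=1$ is the model problem of the vectorial calculus of variations in $L^\infty$ \cite{K}. The existence theory of Barron, Jensen and Wang \cite{BJW} for absolute minimizers requires $n=1$ or $q=1$.

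The proof has two parts. First we divide $\Omega$ into a set on which no improvement is possible and a family of \emph{cells}. In a cell the optimal bound $M$ is dictated by the boundary, and can be strictly lowered near each interior point. We then spend this slack. Between any two balls in a cell we build a thin corridor, filled with a continuous family of closed curves along which $\nabla^{m-1}F$ moves almost as fast as the bound $M$ allows. A competitor that agrees with $F$ along one curve, and has a smaller bound wherever it differs from $F$, must agree with $F$ along all of them. For a generic minimizer, therefore, any improvement spreads over the whole cell, which is impossible.

Several ingredients have a history. Baire category is a standard tool for differential inclusions \cite{DM}. The closest use of it that we know is by Kirchheim, Spadaro and Sz\'ekelyhidi \cite{KSS}, who studied when a typical $1$-Lipschitz extension preserves lengths. Saturating the gradient constraint does not by itself give minimality \cite{KS}. Our corridors descend from Whitney's function that is nonconstant on a connected critical set \cite{W2}, and from the holonomic approximation of Eliashberg and Mishachev \cite{EM}. Section \ref{cat1} uses Nash's spiral \cite{N}. Section \ref{cat2} uses the piecewise polynomial extensions of Brehm \cite{B} and Wells \cite{Wells}, and has the finite case treated in \cite{LP} as a prototype.

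Our solutions are in general neither unique nor smooth. We do not construct the \emph{tight} extensions of \cite{SS}, which satisfy a stronger condition. We do not treat the Hilbert--Schmidt norm for $q=1$, $m\geq2$. Outside the two cases at the end of Theorem \ref{thm2}, we do not know whether minimality can be achieved on all nonregular open sets whose boundary has positive measure. This last restriction does not affect Theorem \ref{thm1}.

\section{Notation, definitions, and preliminary lemmas}

From now on $n\geq2$. A \emph{domain} is a nonempty connected open set. Balls are open, and $\lambda B$ is the concentric dilate of $B$. We abbreviate $\|F\|_{\R^n}$ to $\|F\|$. We give $\cX$ the metrizable topology of locally uniform convergence of derivatives through order $m-1$.

For $A\in\cS$ and $e\in\R^n$, let $Ae:=A(e,\cdot,\dots,\cdot)$. Thus $\partial_e\nabla^{m-1}F=(\nabla^mF)e$. For $w\in\R^q$ and $\nu\in\R^n$, let $w\otimes\nu^m\in\cS$ be the map $(v_1,\dots,v_m)\mapsto w\prod_i(\nu\cdot v_i)$. These tensors span $\cS$, by polarization. With $(Ae)_\alpha$ denoting the components of $Ae$, the Lipschitz norm is
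\begin{equation}\label{lipnorm}
|A|=\max_{|e|=1}|Ae|_2,\qquad |Ae|_2^2:=\sum_{|\alpha|=m-1}|(Ae)_\alpha|^2 .
\end{equation}

\begin{lemma}\label{basic}
Let $F,H\in\cX$ and let $U$ be open.
\begin{enumerate}
\item[(a)] If $H\sim_UF$, then $\nabla^mH=\nabla^mF$ almost everywhere outside $U$.
\item[(b)] If $J_xH=J_xF$ on $\partial U$, then $F+\one_U(H-F)$ belongs to $\cX$, and it is $\sim_UF$.
\item[(c)] A sequence in $\cX$ with bounded seminorms, and with bounded jets at one point, has a subsequence converging in $\cX$. The functional $\|\cdot\|_U$ is lower semicontinuous.
\item[(d)] For fixed $\chi\in C_c^\infty(\R^n)$ we have, almost everywhere,
\[
\nabla^m\bigl(F+\chi(H-F)\bigr)=(1-\chi)\nabla^mF+\chi\nabla^mH+O\bigl(\|H-F\|_{C^{m-1}(\supp\chi)}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The gradient of a Lipschitz function vanishes almost everywhere on its zero set, which gives (a). For $|\beta|\leq m-1$, the function $\one_U\partial^\beta(H-F)$ is locally Lipschitz, with gradient $\one_U\nabla\partial^\beta(H-F)$ almost everywhere. Induction on $|\beta|$ gives (b). Part (c) follows from the Arzel\`a--Ascoli theorem and convergence of $\nabla^m$ in distributions. Part (d) is Leibniz's rule.
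\end{proof}

For an open set $V\neq\R^n$, define
\[
\cK(F,V):=\{H\in\cX: H\sim_VF,\ \|H\|_V\leq\|F\|_V\}.
\]
This set is convex, and it is compact by (a) and (c). We say that $G\in\cX$ is \emph{$M$-strict on $V$} if $\|G\|_{V'}<M$ for every open $V'\Subset V$.

\section{Taut directions}

For $A\in\cS$ and a unit vector $e$, set
\[
|A|_e:=\min\{|A'|:A'\in\cS,\ A'e=Ae\}.
\]
This is a seminorm in $A$, bounded by $|A|$. We call $e$ \emph{taut} for $A$ if $|A|_e=|A|$.

\subsection{Admissible norms}

\begin{definition}\label{adm}
A norm on $\cS$ is admissible if one of the following holds.
\begin{enumerate}
\item[(I)] There are $A_*\in\cS$ with $|A_*|=1$, and a two-dimensional subspace $\Pi\subset\R^n$, such that every unit vector in $\Pi$ is taut for $A_*$.
\item[(II)] We have $q\geq2$, and $|w\otimes e^m|=|w|$ and $|A|\geq|A(e,\dots,e)|$ for all $w\in\R^q$, $A\in\cS$ and unit vectors $e$.
\end{enumerate}
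\end{definition}

Under (II) we have $|w\otimes e^m|_e=|w|$. For $q\geq2$, condition (II) holds for the Hilbert--Schmidt norm. When $m=1$ it holds for every unitarily invariant norm, after multiplication by a constant.

We check (I) for the other two examples, with $\Pi$ the $(x_1,x_2)$-plane and $w$ a unit vector.

For the Lipschitz norm we have $|A|_e\geq|Ae|_2$. Take $A_*=\nabla^m(w(x_1^m+x_2^m)/m!)$ if $m\geq2$. Take $A_*=\nabla(x_1,x_2,0,\dots,0)$ if $m=1$ and $q\geq2$. In both cases $|A_*e|_2$ is the length of the projection of $e$ on $\Pi$, so (I) holds.

For $\max_{|\alpha|=m}|\partial^\alpha F|$ with $m\geq2$, let $A_*$ have components $w$ at $\partial_1^m$, $-w$ at $\partial_1^{m-2}\partial_2^2$, and zero elsewhere. Suppose that $A'e=A_*e$ with $e\in\Pi$. The restriction of $A'-A_*$ to $\Pi$ is $t\otimes\nu^m$, for some $t\in\R^q$ and $\nu\in\Pi$ orthogonal to $e$. The inner products of the two components of $A'$ with $w$ are then $1+\tau\nu_1^2$ and $-1+\tau\nu_2^2$, where $\tau=(t\cdot w)\nu_1^{m-2}$. One of them has absolute value at least $1$, so $|A'|\geq1$.

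\subsection{Contact sets}

\begin{definition}
Let $a\geq0$. A closed set $C$ is an $a$-contact set of $F\in\cX$ if there exists $H\in\cX$ with $J_xH=J_xF$ on $C$ and $\|H\|_{\R^n\setminus C}\leq a$.
\end{definition}

Fix such $C$ and $H$, a unit vector $e$, and $A\in\cS$ with $|A|_e>a$. By the Hahn--Banach theorem there is a linear functional $\ell$ with
\begin{equation}\label{ell}
\ell(Ae)=|A|_e,\qquad |\ell(A'e)|\leq|A'|\quad\text{for all }A'\in\cS.
\end{equation}
The function $g:=\ell(\nabla^{m-1}F-\nabla^{m-1}H)$ is Lipschitz and vanishes on $C$. Let $\kappa:=(|A|_e-a)/2$, and let $Q$ be an open set on which $|\nabla^mF-A|\leq\kappa$. Then $\partial_eg\geq\kappa$ almost everywhere in $Q\setminus C$. By Fubini's theorem and continuity,
\begin{equation}\label{mono}
g(z+te)-g(z)\geq\kappa t\quad\text{if } t>0 \text{ and the open segment }(z,z+te)\text{ lies in }Q\setminus C.
\end{equation}

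\begin{lemma}[Sweeping lemma]\label{sweep}
Let $C$ be an $a$-contact set of $F$. Let $\gamma_s$, $0\leq s\leq1$, be closed regular $C^1$ curves that depend continuously on $s$ in the uniform norm. Suppose that $F$ is $C^m$ near each $\gamma_s$, and that $|\nabla^mF(x)|_e>a$ whenever $e$ is a unit tangent to $\gamma_s$ at $x$. If $\gamma_0\subset C$, then $\gamma_1\subset C$.
\end{lemma}

\begin{proof}
The set of $s$ with $\gamma_s\subset C$ is closed. To see that it is open, it suffices to show that $\gamma_s\subset C$ implies $\gamma_s\subset\inte C$.

Let $x\in\gamma_s\subset C$, with unit tangent $e$. Apply \eqref{mono} with $A=\nabla^mF(x)$ and $Q$ a small ball about $x$. Since $e$ is tangent to a curve in $C$, we have $\dist(x\pm re,C)=o(r)$, and so $g(x\pm re)=o(r)$. Fix $r>0$ so small that $x\pm re\in Q$ and $|g(x\pm re)|<\kappa r$.

Suppose that points $z\notin C$ come arbitrarily close to $x$. If $g(z)\geq0$, the segment $[z,z+re]$ misses $C$, because at its first point in $C$ the function $g$ would be positive by \eqref{mono}. Hence $g(z+re)\geq\kappa r$. If $g(z)\leq0$, we get $g(z-re)\leq-\kappa r$ in the same way. Letting $z\to x$ contradicts the choice of $r$.
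\end{proof}

We write $C_j\to C$ if $\dist(\cdot,C_j)\to\dist(\cdot,C)$ locally uniformly. Then every point of $C$ is a limit of points of the $C_j$, and every compact set disjoint from $C$ is eventually disjoint from $C_j$.

\begin{lemma}\label{closed}
Let $V\neq\R^n$ be open, and let $G_j\to G$ in $\cK(F,V)$. Let $C_j\supset\R^n\setminus V$ be an $a$-contact set of $G_j$. Then a subsequence of $(C_j)$ converges to an $a$-contact set of $G$.
\end{lemma}

\begin{proof}
Let $H_j$ be as in the definition of a contact set. By Lemma \ref{basic}(a), $\|H_j\|\leq\max(a,\|F\|)$. Also $H_j$ has the jets of $F$ outside $V$. Passing to a subsequence, we have $H_j\to H$ in $\cX$ and $C_j\to C$, by the Arzel\`a--Ascoli theorem. Then $J_xH=J_xG$ on $C$. Lower semicontinuity gives $\|H\|_U\leq a$ for every open $U\Subset\R^n\setminus C$.
\end{proof}

\section{Corridors}

In this section the norm on $\cS$ is arbitrary. We show that a small perturbation of a strict function can make $\nabla^mF$ close to a prescribed tensor on a domain joining two given balls.

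\begin{lemma}\label{bricks}
Let $w\in\R^q$, let $\nu$ be a unit vector, and let $\eta>0$. There exist a smooth function $\varphi:\R^n\to\R^q$, bounded together with each of its derivatives, a closed set $Z$, and a number $L$, such that:
\begin{enumerate}
\item[(a)] $|\nabla^m\varphi-w\otimes\nu^m|\leq\eta$ outside $Z$;
\item[(b)] every polygonal path is within uniform distance $L$ of a path that misses $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth $1$-periodic function $h$ with $h^{(m)}=1$ outside $\Z+[-\frac18,\frac18]$. To do so, start from a periodic function of mean zero with this property, and take periodic primitives of mean zero $m$ times. Choose a smooth $1$-periodic function $\rho$ with $\rho=0$ on $[-\frac18,\frac18]$ and $\rho=1$ on $[\frac38,\frac58]$.

Let $\nu'$ be a unit vector orthogonal to $\nu$. For small $\theta>0$, put $s=\nu\cdot x$ and $t=\theta\,\nu'\cdot x$, and define
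\[
\varphi(x):=\bigl[\rho(t)h(s)+(1-\rho(t))h(s-\tfrac12)\bigr]w.
\]
Every derivative that falls on $\rho$ produces a factor $\theta$. Hence
\[
\nabla^m\varphi=\bigl[\rho(t)h^{(m)}(s)+(1-\rho(t))h^{(m)}(s-\tfrac12)\bigr]\,w\otimes\nu^m+O(\theta).
\]
The bracket equals $1$ unless $(s,t)$ lies in a translate of $R=[-\frac18,\frac18]\times[\frac18,\frac78]$ by a vector in $\Z^2$ or in $\Z^2+(\frac12,\frac12)$. Let $Z$ be the set of $x$ for which $(s,t)$ lies in such a translate. Then (a) holds for small $\theta$.

The translates of $R$ are at mutual distance at least $\frac14$. Enlarge them slightly to disjoint congruent closed rectangles $R'$. The projection of a polygonal path to the $(s,t)$-plane spends finitely many time intervals in these rectangles. On each such interval, replace the projection by a path in $\partial R'$ with the same entry and exit points. An end of the original path inside $R'$ is moved to $\partial R'$. Keep the other $n-2$ coordinates unchanged. This proves (b).
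\end{proof}

\begin{proposition}[Corridor lemma]\label{corridor}
Let $F\in\cX$ be $M$-strict on a domain $V$. Let $B_1,B_2\subset V$ be balls, let $A\in\cS$ with $|A|<M$, and let $\epsilon>0$. There exist $\widetilde F\in\cX$ and a domain $D\subset V$ meeting both $B_1$ and $B_2$, such that:
\begin{enumerate}
\item[(a)] $\widetilde F-F$ has compact support in $V$, and $\|\widetilde F-F\|_{C^{m-1}}<\epsilon$;
\item[(b)] $\|\widetilde F\|_V\leq M$;
\item[(c)] $\widetilde F$ is smooth on $D$, and $|\nabla^m\widetilde F-A|<\epsilon$ there.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a domain $D_0\Subset V$ meeting both balls. Apply Lemma \ref{basic}(d) with $H$ a fine mollification of $F$, and with a cutoff $0\leq\chi\leq1$ supported in $V$ and equal to $1$ near $\overline{D_0}$. This preserves strictness and changes $F$ arbitrarily little in $C^{m-1}$. So we may assume that $F$ is smooth near $\overline{D_0}$. Fix $M_0<M$ with $|A|\leq M_0$ and $\|F\|_{D_0}\leq M_0$.

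Fix a basis $w_j\otimes\nu_j^m$, $1\leq j\leq d$, of $\cS$, with $|\nu_j|=1$. On $D_0$ write
\[
A-\nabla^mF(x)=\sum_{j=1}^d b_j(x)\,w_j\otimes\nu_j^m,
\]
where the $b_j$ are smooth and bounded by some $b>0$. Choose $\eta>0$ with
\[
2bd\eta<\min\{\epsilon,(M-M_0)/2\}.
\]
Let $\varphi_j$ and $Z_j$ be given by Lemma \ref{bricks} for $(w_j,\nu_j,\eta)$.

For a large integer $K$, define tensor fields on $D_0$ by $A_0:=\nabla^mF$ and
\[
A_i:=A_{i-1}+K^{-1}b_j\,w_j\otimes\nu_j^m\qquad(1\leq i\leq Kd,\ \ j\equiv i \bmod d).
\]
We have $A_{kd}=(1-k/K)\nabla^mF+(k/K)A$, so $|A_i|\leq M_0+O(1/K)$ uniformly in $i$. Fix $K$ so large that, for all $i$ and $j$,
\begin{equation}\label{room}
\sup_{D_0}|A_i|+2bd\eta+K^{-1}b\sup|\nabla^m\varphi_j|<M.
\end{equation}

We construct functions $F_i$, smooth on $D_0$, and domains $D_i\subset D_0$ meeting both balls, such that $\|F_i\|_V\leq M$ and
\begin{equation}\label{track}
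|\nabla^mF_i-A_i|\leq 2b\eta\, i/K\quad\text{on }D_i.
\end{equation}
For $i=0$ take $F$ and $D_0$. Given $F_{i-1}$ and $D_{i-1}$, choose a polygonal path $c$ in $D_{i-1}$ from $B_2$ to $B_1$. Choose $\chi\in C_c^\infty(D_{i-1})$ with $0\leq\chi\leq1$ and $\chi=1$ on an open neighborhood $N$ of $c$. With $j\equiv i \bmod d$, put
\[
F_i(x):=F_{i-1}(x)+K^{-1}\lambda^{-m}\chi(x)b_j(x)\varphi_j(\lambda x).
\]
As $\lambda\to\infty$, the added term tends to zero in $C^{m-1}$, and uniformly
\[
\nabla^mF_i(x)=\nabla^mF_{i-1}(x)+K^{-1}\chi(x)b_j(x)(\nabla^m\varphi_j)(\lambda x)+o(1).
\]
For large $\lambda$, \eqref{room} and \eqref{track} give $|\nabla^mF_i|<M$ on $D_{i-1}$. Elsewhere nothing has changed. On the open set $N\setminus\lambda^{-1}Z_j$, the error in \eqref{track} grows by at most $b\eta/K+o(1)\leq2b\eta/K$. By Lemma \ref{bricks}(b), applied to $\lambda c$, this open set contains a path from $B_2$ to $B_1$ when $\lambda$ is large. Let $D_i$ be the component containing that path.

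Take $\widetilde F:=F_{Kd}$ and $D:=D_{Kd}$. Since $A_{Kd}=A$, (c) follows from \eqref{track}. Property (a) holds if each $\lambda$ is chosen large enough.
\end{proof}

\section{The Local Main Lemma}

For the rest of the paper the norm on $\cS$ is admissible. The \emph{special cases} are the two cases at the end of Theorem \ref{thm2}.

\begin{definition}
A domain $V\neq\R^n$ is a cell for $F\in\cX$ if $F$ is minimal on $V$, and every point of $V$ has an open neighborhood $U\subset V$ such that $\|H\|_U<\|F\|_V$ for some $H\in\cK(F,V)$.
\end{definition}

\begin{lemma}[Local Main Lemma]\label{lml}
Let $V$ be a cell for $F$, and let $M=\|F\|_V$. A residual set of functions $G\in\cK(F,V)$ has the following property. Suppose that $U\subset V$ is open and nonempty, that $H\sim_UG$, and that $\|H\|_U<M$. Then:
\begin{enumerate}
\item[(a)] $U$ is dense in $V$;
\item[(b)] in the special cases, $\Vol(V\setminus U)=0$.
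\end{enumerate}
\end{lemma}

\subsection{Theorem \ref{thm2} implies Theorem \ref{thm1}}

We first find an extension $F_0$ of least seminorm. If jets are prescribed, this is Lemma \ref{basic}(c). If values are prescribed, write a minimizing sequence as $P_j+G_j$, where $P_j$ is the $(m-1)$-jet at a fixed point. Along a subsequence $G_j\to G$, and so $P_j\to f-G$ pointwise on $E$. The restrictions to $E$ of polynomials of degree less than $m$ form a finite-dimensional space. Hence $f-G=P$ on $E$ for some such polynomial $P$, and we take $F_0=P+G$.

Apply Theorem \ref{thm2} with the Lipschitz norm and $\Omega=\R^n\setminus E$. The resulting $F$ is minimal on $\Omega$, so $\|F\|\leq\|F_0\|$ by Lemma \ref{basic}(a). Thus $F$ is an extension of least seminorm.

Let $U\subset\Omega$ be open and nonempty, and let $H\in\cX$ have the same jets as $F$ on $\partial U$. The set $U^*:=\Omega\cap\inte\overline U$ contains $U$, is regular in $\Omega$, and satisfies $\partial U^*\subset\partial U$. Comparing $F$ with $F+\one_{U^*}(H-F)$ gives
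\[
\|F\|_U\leq\|F\|_{U^*}\leq\|H\|_{U^*}\leq\|H\|.
\]
Therefore $H+\one_U(F-H)$ has seminorm at most $\|H\|$. It has the jets of $F$ on $\overline U$, so $L(F;\overline U)\leq L(F;\partial U)$. The reverse inequality is trivial. \qed

\subsection{Organization}

Section \ref{decomp} confines all possible improvements to a family of cells. Sections \ref{cat1} and \ref{cat2} prove parts (a) and (b) of the Local Main Lemma. Section \ref{final} combines these results to prove Theorem \ref{thm2}.

\section{The Main Decomposition Lemma}\label{decomp}

Fix $\Omega$ and $F_0$ as in Theorem \ref{thm2}. Consider pairs $(F,\Lambda)$ with $F\sim_\Omega F_0$ and $\Lambda\subset\Omega$ open. Put
\[
\cZ(F,\Lambda):=\{G\in\cX: G\sim_\Lambda F,\ \|G\|_V\leq\|F\|_V\text{ for each component }V\text{ of }\Lambda\}.
\]
This set is compact and contains $F$. We call the pair \emph{good} if, for every $G\in\cZ(F,\Lambda)$, every domain $U\subset\Omega$ on which $G$ is not minimal is contained in $\Lambda$.

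\begin{lemma}[Main Decomposition Lemma]\label{mdl}
There is a good pair $(F,\Lambda)$ such that every component of $\Lambda$ is a cell for $F$.
\end{lemma}

\begin{proof}
Write $(F',\Lambda')\preceq(F,\Lambda)$ if $\Lambda'\subset\Lambda$ and $F'\in\cZ(F,\Lambda)$. In that case
\begin{equation}\label{nest}
\cZ(F',\Lambda')\subset\cZ(F,\Lambda).
\end{equation}
Indeed, let $G\in\cZ(F',\Lambda')$ and let $V$ be a component of $\Lambda$. The set $V\cap\Lambda'$ is a union of components of $\Lambda'$, so Lemma \ref{basic}(a) gives $\|G\|_V\leq\|F'\|_V\leq\|F\|_V$. It follows that $\preceq$ is a preorder.

The pair $(F_0,\Omega)$ is good. Let $(F_i,\Lambda_i)$ be a nonempty chain of good pairs. By \eqref{nest} and compactness, some $F$ belongs to all the sets $\cZ(F_i,\Lambda_i)$. Put $\Lambda:=\inte\bigcap_i\Lambda_i$. Then $(F,\Lambda)\preceq(F_i,\Lambda_i)$ for all $i$. If $G\in\cZ(F,\Lambda)$ is not minimal on a domain $U\subset\Omega$, then $U\subset\Lambda_i$ for all $i$ by \eqref{nest}, and so $U\subset\Lambda$. Thus every chain of good pairs has a good lower bound. By Zorn's lemma there is a good pair $(F,\Lambda)$ such that every good pair below it is also above it.

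Let $V$ be a component of $\Lambda$, and let $M=\|F\|_V$. Suppose that $F'\sim_VF$ and $\|F'\|_V<M$. Then $(F',\Lambda)\preceq(F,\Lambda)$, and $(F',\Lambda)$ is good by \eqref{nest}. But $F\notin\cZ(F',\Lambda)$, a contradiction. Hence $F$ is minimal on $V$.

Let $W$ be the union of the open sets $U\subset V$ such that $\|H\|_U<M$ for some $H\in\cK(F,V)$. Put $\Lambda':=(\Lambda\setminus V)\cup W$, so that $(F,\Lambda')\preceq(F,\Lambda)$. We claim that $(F,\Lambda')$ is good.

Suppose that $G\in\cZ(F,\Lambda')$ is not minimal on a domain $U\subset\Omega$. By \eqref{nest}, $U$ lies in a component of $\Lambda$, and we need only consider $U\subset V$. There is $H\sim_UG$ with $\|H\|_U<\|G\|_U\leq M$. The functions $H$ and $F$ have the same jets on $\partial V$, and $\|H\|_V\leq M$. Hence $F+\one_V(H-F)\in\cK(F,V)$, which shows that $U\subset W$. This proves the claim.

By the choice of $(F,\Lambda)$ we have $\Lambda'=\Lambda$. Thus $W=V$, and $V$ is a cell.
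\end{proof}

\section{The Category Argument I: Density}\label{cat1}

Fix a cell $V$ for $F$, and write $M=\|F\|_V>0$ and $\cK=\cK(F,V)$. The space $\cK$ is compact and metrizable, so Baire's theorem applies to it.

The $M$-strict functions are dense in $\cK$. To see this, cover $V$ by open sets $U_j$, $j\geq1$, with $\|H_j\|_{U_j}<M$ for some $H_j\in\cK$. Then $H_*:=\sum_j2^{-j}H_j\in\cK$ is $M$-strict on $V$. So is $(1-t)G+tH_*$, for every $G\in\cK$ and $0<t\leq1$.

For disjoint balls $B_1,B_2\subset V$ and $0\leq a<M$, let $\cF(B_1,B_2,a)$ be the set of $G\in\cK$ that have an $a$-contact set $C$ with
\[
C\supset(\R^n\setminus V)\cup B_2,\qquad C\cap B_1=\emptyset.
\]
This set is closed by Lemma \ref{closed}.

\begin{lemma}\label{nd1}
The set $\cF(B_1,B_2,a)$ is nowhere dense in $\cK$.
\end{lemma}

\begin{proof}
Let $G\in\cK$ be $M$-strict, and let $0<\epsilon<(M-a)/4$. We find a function in $\cK$, within $2\epsilon$ of $G$ in $C^{m-1}$, that satisfies the hypotheses of Lemma \ref{sweep} for a family of curves with $\gamma_0\subset B_2$ and $\gamma_1\cap B_1\neq\emptyset$. By that lemma, such a function does not belong to $\cF(B_1,B_2,a)$.

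\emph{Case (I).} Apply Proposition \ref{corridor} with $A=(M-\epsilon)A_*$. We obtain $\widetilde G\in\cK$ and a domain $D$ on which
\[
|\nabla^m\widetilde G|_e\geq M-2\epsilon>a\qquad\text{for all unit vectors }e\in\Pi.
\]
Take for $\gamma_s$ the circles parallel to $\Pi$, of a small fixed radius, whose centers move along a path in $D$ from $B_2$ to $B_1$.

\emph{Case (II).} Apply Proposition \ref{corridor} with $A=0$. We obtain $\widetilde G\in\cK$ and a domain $D$ on which $\widetilde G$ is smooth and $|\nabla^m\widetilde G|<\epsilon$. Choose a smooth embedded arc $c$ in $D$ with $c(0)\in B_2$ and $c(1)\in B_1$.

We construct the curves $\gamma_s$, an open set $N\subset D$ containing them, and a smooth map $\omega$ from $N$ to the unit circle of $\mathbb C$. Writing $\omega=\exp(i\psi)$ locally, we require that $\nabla\psi$ be nowhere zero and be tangent to each $\gamma_s$.

If $n=2$, take a bounded simply connected domain $N'$ with $c\subset N'\subset D$. Let $\zeta$ map $N'$ conformally onto the unit disc, with $\zeta(c(0))=0$. Put $N=N'\setminus\{c(0)\}$ and $\omega=\zeta/|\zeta|$. The curves are the level sets $|\zeta|=r$, as $r$ increases from a small positive value to $|\zeta(c(1))|$.

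If $n\geq3$, extend $c$ slightly. Choose an orthonormal frame $v_1(s),\dots,v_{n-1}(s)$ of its normal bundle with each $v_j'$ parallel to $c'$. The map $(s,y)\mapsto c(s)+\sum_jy_jv_j(s)$ gives orthogonal coordinates on a thin tube in $D$. Let $N$ be this tube with $\{y_1=y_2=0\}$ removed, and put $\omega=(y_1+iy_2)/|y_1+iy_2|$. Let $\gamma_s$ be the circle of a small fixed radius about $c(s)$ in the plane of $v_1(s)$ and $v_2(s)$.

Identify $\mathbb C$ with a plane in $\R^q$. Choose $\chi\in C_c^\infty(N)$ with $0\leq\chi\leq1$ and $\chi=1$ near $\bigcup_s\gamma_s$. For a large integer $k$, put
\[
G_k:=\widetilde G+(M-2\epsilon)\,\chi\,(k|\nabla\psi|)^{-m}\,\omega^k.
\]
Then $G_k-\widetilde G\to0$ in $C^{m-1}$. With $e=\nabla\psi/|\nabla\psi|$, we have on $N$
\[
\nabla^mG_k=\nabla^m\widetilde G+(M-2\epsilon)\,\chi\,(i^m\omega^k)\otimes e^m+O(1/k).
\]
By (II), $|\nabla^mG_k|\leq M-\epsilon+O(1/k)$ on $N$, so $G_k\in\cK$ for large $k$. On the curves, $e$ is tangent and
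\[
|\nabla^mG_k|_e\geq M-3\epsilon-O(1/k)>a.
\]
Thus $G_k$ is the required function.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lml}(a)]
Remove from $\cK$ the countably many sets $\cF(B_1,B_2,a)$ with rational $a$ and rational centers and radii. Let $G$ belong to the remaining residual set, and let $U$ and $H$ be as in the lemma. The set $\R^n\setminus U$ is an $a$-contact set of $G$ for some rational $a<M$. If $U$ were not dense in $V$, we could choose rational balls $B_1\subset U$ and $B_2\subset V\setminus\overline U$. Then $G\in\cF(B_1,B_2,a)$, a contradiction.
\end{proof}

\section{The Category Argument II: Full measure}\label{cat2}

In this section we are in one of the special cases, and we use two classical theorems.

\begin{theorem}[Brehm \cite{B}]
Let $S\subset\R^n$ be finite, and let $p\geq n$. Every $1$-Lipschitz map from $S$ to $\R^p$ extends to a continuous map from $\R^n$ to $\R^p$ that is an affine isometry on each simplex of a locally finite triangulation.
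\end{theorem}

\begin{theorem}[Wells {\cite[Section 4]{Wells}}]
Let $S\subset\R^n$ be finite, let $M'>0$, and let $P_x$, $x\in S$, be real affine functions. Suppose that
\begin{equation}\label{wells}
P_y(z)-P_x(z)\leq\tfrac{M'}{2}\bigl(|z-x|^2+|z-y|^2\bigr)\qquad(x,y\in S,\ z\in\R^n).
\end{equation}
Then there is $P\in C^{1,1}(\R^n)$ with $J_xP=P_x$ on $S$ and the following structure. Finitely many convex polyhedra cover $\R^n$, and on each of them $P$ is a quadratic polynomial whose Hessian has all its eigenvalues in $\{M',-M'\}$.
\end{theorem}

Wells states \eqref{wells} in the equivalent form obtained by optimizing over $z$. The worst case is
\begin{equation}\label{worst}
z=\frac{x+y}{2}+\frac{\nabla P_y-\nabla P_x}{2M'}.
\end{equation}

\begin{lemma}\label{pw}
Let $G\in\cX$ and let $B$ be a ball with $\|G\|_{4B}<M'$. There are functions $P\in\cX$ with $\|P\|\leq M'$, arbitrarily close to $G$ in $C^{m-1}(2B)$, with the following property. Finitely many hyperplanes cut $B$ into open convex pieces. On each piece $Q$, the tensor $\nabla^mP$ is a constant $A_Q$, and $|A_Q|_e=M'$ for all unit vectors $e$ in some two-dimensional subspace $\Pi_Q$.
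\end{lemma}

\begin{proof}
Let $S\subset2B$ be finite. We find $P$ with the stated structure and with the jets of $G$ on $S$. By Taylor's theorem, $P\to G$ in $C^{m-1}(2B)$ as the mesh of $S$ tends to zero.

For $m=1$, apply Brehm's theorem to $G/M'$ with $p=\max(n,q)$. Multiply by $M'$, and project orthogonally onto $\R^q$. Each linear part has $\min(n,q)\geq2$ singular values equal to $M'$, and no larger one.

For $m=2$ and $q=1$, put $P_x=J_xG$. The point \eqref{worst} lies in $4B$, and at this point \eqref{wells} follows by comparing $P_x(z)$ and $P_y(z)$ with $G(z)$. So Wells's theorem applies, and each Hessian is $M'$ times an orthogonal matrix.

In both cases, cut $B$ by the hyperplanes of the facets of the finitely many polyhedra that meet it, and use $|Ae|_2\leq|A|_e\leq|A|$.
\end{proof}

\begin{lemma}\label{dich}
Let $P$, $B$ and $M'$ be as in Lemma \ref{pw}. Suppose that $\widetilde G\in\cX$ equals $P$ on $B$, and that $C$ is an $a$-contact set of $\widetilde G$, with $a<M'$. Then either $B\subset C$ or $\Vol(B\cap C)=0$.
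\end{lemma}

\begin{proof}
Let $Q$ be a piece. By \eqref{mono}, no segment in $Q$ parallel to $\Pi_Q$ has its endpoints in $C$ and its interior outside $C$. Hence $C\cap Q$ meets each plane parallel to $\Pi_Q$ in a convex set. If $\Vol(C\cap Q)>0$, one of these sets has positive area, and so contains a circle. This circle can be shrunk and translated within $Q$ to pass through any given point of $Q$. By Lemma \ref{sweep}, $Q\subset C$. Thus each piece either lies in $C$ or meets it in a null set.

Suppose that both kinds occur. Then there are pieces $Q'\subset C$ and $Q$, with $\Vol(Q\cap C)=0$, that share an $(n-1)$-dimensional face in $B$. This face lies in $C$. It contains a nondegenerate segment $[x,x+re]$ with $e$ a unit vector in $\Pi_Q$, because a hyperplane through the origin meets $\Pi_Q$ in at least a line. Form $g$ and $\kappa$ as in \eqref{mono}, with $F=\widetilde G$ and $A=A_Q$. Then $\partial_eg\geq\kappa$ almost everywhere in $Q$. By continuity $g(x+re)-g(x)\geq\kappa r$. This is impossible, since $g$ vanishes on $C$.
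\end{proof}

\begin{proof}[Proof of Lemma \ref{lml}(b)]
Let $B_1\subset B$ be balls with $4B\Subset V$, and let $0\leq a<M$ and $\eta>0$. Let $\cF'(B_1,B,a,\eta)$ be the set of $G\in\cK$ that have an $a$-contact set $C\supset\R^n\setminus V$ with
\[
C\cap B_1=\emptyset,\qquad \Vol(C\cap\overline B)\geq\eta.
\]
If $C_j\to C$, then every neighborhood of $C\cap\overline B$ eventually contains $C_j\cap\overline B$. So the volume inequality passes to the limit, and $\cF'$ is closed by Lemma \ref{closed}.

Let $G\in\cK$ be $M$-strict, and choose $M'$ with $\max(a,\|G\|_{4B})<M'<M$. Fix $\chi\in C_c^\infty(2B)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B$. With $P$ from Lemma \ref{pw}, put $\widetilde G:=G+\chi(P-G)$. As $P\to G$ in $C^{m-1}(2B)$, we have $\widetilde G\to G$, and eventually $\widetilde G\in\cK$ by Lemma \ref{basic}(d). By Lemma \ref{dich}, $\widetilde G\notin\cF'$. Hence $\cF'$ is nowhere dense.

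Remove also the sets $\cF'$ with rational parameters from the residual set of part (a). Let $G$ belong to what remains, and let $U$ and $H$ be as in the lemma. By (a), every rational ball $B$ with $4B\Subset V$ contains a rational ball $B_1\subset U$. Since $G\notin\cF'(B_1,B,a,\eta)$ for all rational $a<M$ and $\eta>0$, we get $\Vol(B\setminus U)=0$. Countably many such balls cover $V$.
\end{proof}

\section{The proof of Theorem \ref{thm2}: Putting it all together}\label{final}

Let $(F,\Lambda)$ be given by the Main Decomposition Lemma. For each component $V$ of $\Lambda$, choose $G_V\in\cK(F,V)$ as in the Local Main Lemma, and put
\[
G:=F+\sum_V(G_V-F).
\]
The term indexed by $V$ vanishes outside $V$, so the sum converges pointwise. Its partial sums lie in the compact set $\cZ(F,\Lambda)$. Hence $G\in\cZ(F,\Lambda)$, and in particular $G\sim_\Omega F_0$.

Let $U\subset\Omega$ be open. Unless we are in a special case, assume that $U$ is regular in $\Omega$. Suppose, for a contradiction, that $H\sim_UG$ and $\|H\|_U<\|G\|_U$. Some component $U_0$ of $U$ satisfies $\|H\|_{U_0}<\|G\|_{U_0}$. The jets of $H$ and $G$ agree on $\partial U_0$, so Lemma \ref{basic}(b) shows that $G$ is not minimal on $U_0$. Since $(F,\Lambda)$ is good, $U_0$ lies in a component $V$ of $\Lambda$.

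Put $H_1:=G_V+\one_{U_0}(H-G)$. Then $H_1\sim_{U_0}G_V$, and $H_1=H$ on $U_0$. Consequently
\[
\|H_1\|_{U_0}<\|G\|_{U_0}\leq\|F\|_V.
\]
In the special cases, the Local Main Lemma gives $\Vol(V\setminus U_0)=0$. Otherwise it shows that $U_0$ is dense in $V$. Then $V\subset\Omega\cap\inte\overline U=U$, and since $V$ is connected, $V=U_0$. In both situations
\[
\|H_1\|_V=\|H_1\|_{U_0}<\|F\|_V.
\]
But $H_1\sim_VF$, and $F$ is minimal on the cell $V$. This contradiction shows that $G$ is minimal on $U$. Theorem \ref{thm2} is proved, and with it Theorem \ref{thm1}. \qed

\begin{thebibliography}{99}

\bibitem{A} G.~Aronsson, \emph{Extension of functions satisfying Lipschitz conditions}, Ark. Mat. \textbf{6} (1967), 551--561.

\bibitem{ALM} D.~Azagra, E.~Le Gruyer, and C.~Mudarra, \emph{Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of $1$-jets in Hilbert and superreflexive spaces}, J. Funct. Anal. \textbf{274} (2018), 3003--3032.

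\bibitem{BJW} E.~N.~Barron, R.~R.~Jensen, and C.~Y.~Wang, \emph{The Euler equation and absolute minimizers of $L^\infty$ functionals}, Arch. Ration. Mech. Anal. \textbf{157} (2001), 255--283.

\bibitem{B} U.~Brehm, \emph{Extensions of distance reducing mappings to piecewise congruent mappings on $\R^m$}, J. Geom. \textbf{16} (1981), 187--193.

\bibitem{CFIK} J.~Carruth, A.~Frei-Pearson, A.~Israel, and B.~Klartag, \emph{A coordinate-free proof of the finiteness principle for the Whitney extension problem}, arXiv:1808.06658.

\bibitem{DM} B.~Dacorogna and P.~Marcellini, \emph{Implicit partial differential equations}, Birkh\"auser, 1999.

\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem{F1} C.~Fefferman, \emph{A sharp form of Whitney's extension theorem}, Ann. of Math. \textbf{161} (2005), 509--577.

\bibitem{F2} C.~Fefferman, \emph{The $C^m$ norm of a function with prescribed jets II}, Rev. Mat. Iberoam. \textbf{25} (2009), 275--421.

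\bibitem{F3} C.~Fefferman, \emph{Nearly optimal interpolation of data in $C^2(\R^2)$. Part I}, Rev. Mat. Iberoam. \textbf{28} (2012), 415--533.

\bibitem{FK} C.~Fefferman and B.~Klartag, \emph{An example related to Whitney extension with almost minimal $C^m$ norm}, Rev. Mat. Iberoam. \textbf{25} (2009), 423--446.

\bibitem{HL} M.~J.~Hirn and E.~Le Gruyer, \emph{A general theorem of existence of quasi absolutely minimal Lipschitz extensions}, Math. Ann. \textbf{359} (2014), 595--628.

\bibitem{J} R.~Jensen, \emph{Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient}, Arch. Ration. Mech. Anal. \textbf{123} (1993), 51--74.

\bibitem{K} N.~Katzourakis, \emph{$L^\infty$ variational problems for maps and the Aronsson PDE system}, J. Differential Equations \textbf{253} (2012), 2123--2139.

\bibitem{KS} N.~Katzourakis and G.~Shaw, \emph{Counterexamples in calculus of variations in $L^\infty$ through the vectorial eikonal equation}, C. R. Math. Acad. Sci. Paris \textbf{356} (2018), 498--502.

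\bibitem{KSS} B.~Kirchheim, E.~Spadaro, and L.~Sz\'ekelyhidi, Jr., \emph{Equidimensional isometric maps}, Comment. Math. Helv. \textbf{90} (2015), 761--798.

\bibitem{LG} E.~Le Gruyer, \emph{Minimal Lipschitz extensions to differentiable functions defined on a Hilbert space}, Geom. Funct. Anal. \textbf{19} (2009), 1101--1118.

\bibitem{LP} E.~Le Gruyer and T.~V.~Phan, \emph{Sup--inf explicit formulas for minimal Lipschitz extensions for $1$-fields on $\R^n$}, J. Math. Anal. Appl. \textbf{424} (2015), 1161--1185.

\bibitem{NS} A.~Naor and S.~Sheffield, \emph{Absolutely minimal Lipschitz extension of tree-valued mappings}, Math. Ann. \textbf{354} (2012), 1049--1078.

\bibitem{N} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{SS} S.~Sheffield and C.~K.~Smart, \emph{Vector-valued optimal Lipschitz extensions}, Comm. Pure Appl. Math. \textbf{65} (2012), 128--154.

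\bibitem{Wells} J.~C.~Wells, \emph{Differentiable functions on Banach spaces with Lipschitz derivatives}, J. Differential Geom. \textbf{8} (1973), 135--152.

\bibitem{W1} H.~Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. \textbf{36} (1934), 63--89.

\bibitem{W2} H.~Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. \textbf{1} (1935), 514--517.

\end{thebibliography}

\end{document}
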